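\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tin}{\mathrm{in}}
\newcommand{\tout}{\mathrm{out}}
\newcommand{\head}[1]{\medskip\noindent\textbf{\textit{#1}}}

\title{Simulation of minimal effective dynamical systems\\ by minimal SFT on direct products of groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ and $H$ be any two infinite finitely generated groups with decidable word problem. We prove that the product of a minimal effective $G$-subshift and a minimal effective $H$-subshift is a factor of a minimal, strongly aperiodic subshift of finite type on $G\times H$. When the two subshifts are free, the factor map is almost one-to-one. In particular, every such product of groups, and also the Grigorchuk group, carries a minimal strongly aperiodic subshift of finite type.
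\end{abstract}

\section{Introduction}

\subsection{Simulation by subshifts of finite type}

A subshift of finite type (SFT) on a group is the set of colorings of the group which obey finitely many local rules. M.~Hochman~\cite{Ho} proved that every effective dynamical system on a Cantor set is a factor of a sub-action of a $\Z^3$-SFT. For effective subshifts $\Z^2$ is enough, by results of N.~Aubrun and M.~Sablik~\cite{AS} and of B.~Durand, A.~Romashchenko and A.~Shen~\cite{DRS}.

Simulation theorems have since become a main source of strongly aperiodic SFT on groups. They were proved for semidirect products $\Z^2\rtimes G$ by S.~Barbieri and M.~Sablik~\cite{BS}, for products of three infinite groups by S.~Barbieri~\cite{Ba}, and for products with a non-amenable factor by S.~Barbieri, M.~Sablik and V.~Salo~\cite{BSS}. See~\cite[Section 2]{Bi} for a survey.

\subsection{The minimality constraint}

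These theorems say little about the dynamics of the simulating SFT. It contains a computing apparatus, which has its own dynamics and its own degenerate configurations. A basic question is whether it can be made minimal when the simulated system is minimal.

B.~Durand and A.~Romashchenko~\cite{DR} answered positively for subshifts on $\Z^d$, with one more dimension. S.~Gangloff and M.~Sablik~\cite{GS} did so for maps of a Cantor set, using $\Z^3$. Both constructions rely on the geometry of the grid, and both add to the simulated system the odometer of a hierarchy of periodic grids. Beyond $\Z^d$, minimal strongly aperiodic SFT are known on particular groups, for instance on $F_n\times\Z$~\cite{ABH}.

\subsection{Statement of the results}

We show that minimal simulation holds on every direct product, and that the apparatus can be made to add almost nothing to the simulated system.

\begin{theorem}\label{thm.main}
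Let $G$ and $H$ be infinite finitely generated groups with decidable word problem, and let $Y_G$ and $Y_H$ be minimal effective subshifts on $G$ and $H$.
\begin{enumerate}
\item There are a minimal strongly aperiodic $(G\times H)$-SFT $X$ and a factor map $\pi:X\to Y_G\times Y_H$.
\item If $Y_G$ and $Y_H$ are free, $\pi$ can be taken almost one-to-one.
\item If moreover $G$ and $H$ both have an element of infinite order, $\pi$ can also be taken one-to-one above a set which has full measure for every invariant probability measure.
\end{enumerate}
\end{theorem}

Symbolic factors of SFT are effective, so effectiveness is necessary. Taking $Y_H$ to be a point, $G=\Z^d$ and $H=\Z$ gives the theorem of~\cite{DR}. Taking both subshifts to be points leads to the following.

\begin{corollary}\label{cor.groups}
Let $\Gamma$ be a finitely generated, recursively presented group with a finite index subgroup which is a direct product of two infinite groups. Then $\Gamma$ has a minimal strongly aperiodic SFT if and only if its word problem is decidable. In particular, the Grigorchuk group has one, as does every finitely generated branch group with decidable word problem.
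\end{corollary}

With one more factor, the simulated system need not be a subshift.

\begin{theorem}\label{thm.cantor}
Let $G,H_1,H_2$ be infinite finitely generated groups with decidable word problem. Every minimal effective action of $G$ on a closed subset of the Cantor set, with $H_1\times H_2$ acting trivially, is a computable factor of a minimal strongly aperiodic SFT on $G\times H_1\times H_2$.
\end{theorem}

The theorem of~\cite{GS} is the case $G=H_1=H_2=\Z$, applied to the natural extension of the map. Points 2 and 3 of Theorem~\ref{thm.main} go beyond~\cite{DR} already in the plane.

\begin{corollary}\label{cor.plane}
The product of two infinite minimal effective $\Z$-subshifts has an almost one-to-one extension which is a minimal $\Z^2$-SFT. If both subshifts are uniquely ergodic, so is this SFT, and it is measurably isomorphic to their product.
\end{corollary}

For instance, Sturmian subshifts give such a model of the action on the torus generated by the rotations $(a,0)$ and $(0,b)$, for all computable irrational numbers $a,b$.

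\subsection{Mechanisms specific to this construction}

\begin{enumerate}
\item The hierarchy is not periodic. It is a function of the simulated configuration, or of an auxiliary extension of it. This is why no odometer appears.
\item Computations take place on planes, which are products of a path of $G$ and a path of $H$. A pattern meets many paths, whose hierarchies are not aligned. We test it by passing a token from path to path, trying every sequence of addresses.
\item A bounded window can show independent degenerate behaviors in many planes. All of them have to be reproduced simultaneously at a finite level. We do this by encoding them in the \emph{positions} of the next markers of the hierarchy.
\item A machine imposes values on the wires of higher levels, but does not read the computations that they carry. Degenerate behaviors are then confined to a short explicit list.
\end{enumerate}

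\subsection{Comparison with earlier constructions}

That each level verifies the next one is the fixed-point method of~\cite{DRS}; see~\cite{CGPV} for a recent development. Reproducing degenerate behaviors at finite levels is the principle of~\cite{DR,GS}, and our slots descend from the diversification slots of~\cite{DR}. Planes made of paths come from E.~Jeandel~\cite{Je2} and from~\cite{Ba}. We obtain freeness by naming the cells of a hierarchy, as in~\cite{GJS}. Appendix~\ref{app.free} adapts a gluing argument of J.~Frisch and O.~Tamuz~\cite{FT}. No earlier simulation theorem is used in the proofs.

\begin{remark}
We do not decide whether every minimal sofic $\Z^2$-subshift is a factor of a minimal SFT.
\end{remark}

\section{Definitions}

\subsection{Subshifts on groups}

Throughout, $K$ is an infinite finitely generated group with decidable word problem, whose elements are called \textbf{sites}. We fix a finite symmetric generating set, use the distance $|u^{-1}v|$, and write $B_r$ for the ball of radius $r$ about the identity.

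A \textbf{$K$-system} is a nonempty closed subset of $(A_1\times A_2\times\cdots)^K$ which is invariant under the shift $(z\cdot g)(u)=z(gu)$. Here $(A_n)$ is a computable sequence of finite sets, called \textbf{tracks}. A \textbf{subshift} is a system with finitely many tracks. A \textbf{pattern} involves finitely many sites and tracks. An \textbf{SFT} is a subshift defined by finitely many forbidden patterns.

A system is \textbf{minimal} if all its points contain the same patterns. It is \textbf{free}, or \textbf{strongly aperiodic}, if all stabilizers are trivial. A factor map between minimal systems is \textbf{almost one-to-one} if some fibre is a singleton. The points which are alone in their fibre then form a dense $G_\delta$ set. We view $Y_G\times Y_H$ as a $(G\times H)$-subshift through $(g,h)\mapsto(y(g),y'(h))$.

\subsection{Effective systems and local constructions}

A system is \textbf{effective} if it is defined by a recursively enumerable set of forbidden patterns. Every effective action on a closed subset of the Cantor set has this form, by sending a point to its orbit.

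In a minimal effective system, a pattern occurs if and only if forbidding it leaves the empty set. By compactness, the language is therefore decidable, and there is a computable point.

An object attached to the points of a system $Z$, such as a set of sites or a coloring, is \textbf{local} if it is equivariant and can be read at each site from a bounded pattern around that site. When $Z$ is free, minimal and effective, the following operations are effective.

\begin{itemize}
\item[(L1)] Given $R$ and nonempty clopen sets $U_1,\dots,U_n$, find nonempty clopen sets $V_t\subset U_t$ such that the sets $V_t\cdot g$, for $t\le n$ and $g\in B_R$, are pairwise disjoint. Indeed $Z$ has no isolated point, so the $U_t$ contain points of distinct orbits. Small neighborhoods of these points work.
\item[(L2)] Given $R$, find a local coloring which is injective on all balls of radius $R$. By treating its colors one after the other, one can run greedy algorithms on local graphs. This extends a local independent set to a maximal one, and gives a local proper coloring with $\Delta+1$ colors when degrees are at most $\Delta$.
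\end{itemize}

\section{Outline of the construction}

\subsection{Paths}

We start from the following lemma, which is proved in the appendices.

\begin{lemma}\label{lem.paths}
Every minimal effective $K$-system $Y$ is a computable factor of a free minimal effective system $Z$ carrying a local permutation $T$ of $K$ whose orbits are all infinite. If $Y$ is free, the factor map is almost one-to-one. If moreover $K$ has an element of infinite order, then $Z=Y$.
\end{lemma}

The orbits of $T$ are called \textbf{paths}. Being local, $T$ moves sites by at most some distance $m$.

\subsection{Description of the layers}

\begin{itemize}
\item \textbf{\textit{Structure layer}} [Section~\ref{sec.structure}]. On each of the two groups, letters record the simulated configuration, the paths, and a hierarchy of markers along the paths. The intended letters form effective subshifts $W_G$ and $W_H$.
\item \textbf{\textit{Boards layer}} [Section~\ref{sec.boards}]. In each plane, the lines of level $k$ support finite computations, called boards. These enforce the structure of level $k+1$.
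\item \textbf{\textit{Information transports}} [Section~\ref{sec.transport}]. The boards exchange tokens in order to check that the letters belong to $W_G$ and $W_H$. Unused boards display arbitrary behaviors, determined by their positions.
\end{itemize}

Levels start at a large integer $k_0$, fixed in Section~\ref{sec.constants}. For $k\ge k_0$ we put
\[P_k=2^{k!},\qquad Q_k=2^{k!/2},\qquad L_k=\prod_{k_0\le j<k}2P_j,\qquad \rho_k=k+3mL_k.\]

\section{Structure layer}\label{sec.structure}

Let $K$ be $G$ or $H$, and let $Z=Z_K$ and $T$ be given by Lemma~\ref{lem.paths} for $Y_K$. We shall choose local sets
\[K=M_{k_0}\supset M_{k_0+1}\supset\cdots\]
where $M_{k+1}$ is maximal among the subsets of $M_k$ whose elements on a same path are at least $P_k$ steps apart. Steps are counted in $M_k$.

The \textbf{level} of a site is the largest $k$ such that it is in $M_k$, possibly $\infty$. A path has at most one site of infinite level.

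The \textbf{$k$-gap} of $g\in M_{k+1}$ is the part of its path from $g$ included to the next site of $M_{k+1}$ excluded. It has at most $L_{k+1}$ sites. Between $P_k$ and $2P_k-1$ of them are in $M_k$. We number these $0,1,2,\dots$ and call the number the \textbf{$k$-index}. The \textbf{index} of a site of level $k$ is its $k$-index, which is nonzero.

By (L2) we give the $k$-gaps local \textbf{names}, so that distinct gaps at distance at most $k$ have distinct names. It takes $L_{k+1}|B_k|+1$ names, so a name fits in $P_k-1$ bits when $k_0$ is large.

\head{Symbols:} the \textbf{letter} of a site $g$ consists of its symbol in $Y_K$, the two arrows $g^{-1}T^{\pm1}(g)$, and two bits called \textbf{flag} and \textbf{mark}. If $g$ has finite level $k$ and index $i$, then:
\begin{itemize}
\item the flag is $1$ exactly when $g$ is the last site of $M_k$ in its $k$-gap;
\item the mark is the $i$th bit of the name of this gap if $i<P_k$, and is $\lfloor i/2\rfloor \bmod 2$ otherwise.
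\end{itemize}
If $g$ has infinite level, both bits are arbitrary. We denote by $W_K$ the subshift of all configurations of letters obtained in this way from points of $Z$.

\begin{lemma}[Free choice of indices]\label{lem.indices}
The sets $M_k$ can be computed from $k_0$ so that the following holds. Let $k\ge k_0$ and $z\in Z$. Let $g_1,\dots,g_n\in M_k\cap B_{\rho_k}$ lie on distinct paths. Let $i_t\in[P_k,2P_k-3]$ and $f_t\in\{0,1\}$ for $t\le n$. Then there is a nonempty open set of points $\tilde z\in Z$ such that:
\begin{enumerate}
\item on $B_{\rho_k}$, the points $\tilde z$ and $z$ have the same first $k$ tracks, symbols in $Y_K$, arrows and sets $M_j$ for $j\le k$, and the same letters at the sites of level less than $k$;
\item in $\tilde z$, each $g_t$ has level $k$, index $i_t$ and flag $f_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $M_{k_0},\dots,M_k$ and the names of the $j$-gaps for $j<k$ are defined. Take a finite clopen partition of $Z$ which determines the data of point 1. Refine it so that it also determines the paths for $10P_k$ steps on either side of each site of $M_k\cap B_{\rho_k}$.

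A \emph{request} consists of an atom, of sites $g_t\in M_k\cap B_{\rho_k}$ no two of which are within $10P_k$ steps on a path, and of values $i_t,f_t$. There are finitely many requests. By (L1), choose for each one a nonempty clopen subset $V$ of its atom, so that the visits of an orbit to all these sets are very far apart.

At each visit to $V$ and for each $t$, put two sites in $M_{k+1}$: the one $i_t$ steps before $g_t$, and the one $2-f_t$ steps after it. All these sites are at least $P_k$ steps apart. Extend them to a maximal set by (L2). The two sites attached to $g_t$ are less than $2P_k$ steps apart, so nothing is added between them. Hence $V$ has the required properties.
\end{proof}

\head{Global behavior:} the subshift $W_K$ is effective, uniformly in $k_0$. Indeed it is the projection of an effectively closed set of pairs (point of $Z$, letters).

Call $z$ \textbf{regular} if all its sites have finite level. Its letters are then unique. By Lemma~\ref{lem.indices}, the closed set of points for which a given site has infinite level has empty interior. So the regular points form a dense $G_\delta$ set.

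Along the sites of $M_k$ on a path, the $k$-indices obey the following \textbf{counting rule}.
\begin{itemize}
\item[$(C_k)$] The index $0$ is followed by $1$. An index $i\ne0$ is followed by $i+1$ if the flag of its site is $0$. It is followed by $0$ if this flag is $1$, which requires $i\ge P_k-1$. All indices are at most $2P_k-2$.
\end{itemize}
For any sequence of flags, this rule has at most one solution. Indeed a site has index $0$ exactly when the two preceding flags are $0,1$, in this order. By induction, $M_{k+1}$ and the $k$-indices can be read from the letters within a bounded distance.

\begin{lemma}\label{lem.free}
The subshift $W_K$ is free.
\end{lemma}

\begin{proof}
Suppose that $w\cdot\gamma=w$. Left multiplication by $\gamma$ then preserves paths, gaps and names. For $k\ge|\gamma|$, the $k$-gaps containing $1$ and $\gamma$ are at distance at most $k$ and have the same name, so they are equal. Thus $\gamma$ fixes the first site of this gap, and $\gamma=1$.
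\end{proof}

\head{Local rules:} each $(g,h)\in G\times H$ carries a $G$-letter, independent of $h$, and an $H$-letter, independent of $g$. The arrows define permutations of $G$ and $H$, and $(C_{k_0})$ has a solution on each path. Membership in $W_G$ and $W_H$ will be enforced by the next layers.

\section{Boards layer}\label{sec.boards}

A \textbf{plane} is the product of a path of $G$, drawn horizontally, and a path of $H$, drawn vertically. Its elements are \textbf{cells}. Its columns and rows are \textbf{lines}, and they inherit levels, indices and flags from the sites. A line of level $k$ is \textbf{active} if its index is at most $Q_k$, and \textbf{idle} otherwise.

The level of a cell is the smaller level of its two lines. The \textbf{coordinates} of a cell of level $k$ are the $k$-indices of its column and row. They are not both zero.

Each cell $(g,h)\in M_{k+1}\times M_{k+1}$ is the \textbf{corner} of a \textbf{$k$-board}. This board consists of the cells of level $k$ in the product of the $k$-gaps of $g$ and $h$. Its \textbf{position} is the pair of $(k+1)$-indices of $g$ and $h$. Its \textbf{parent} is the $(k+1)$-board whose gaps contain $g$ and $h$. It has four neighbors in its plane. We say that it is \emph{on} the row $h$ and on the column $g$.

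\head{Symbols:} each edge between adjacent cells of a plane carries a vector of $\{0,1\}^c$, divided into a \textbf{data} part and a \textbf{signal} part. A cell stores the vectors of its east and north edges. Its \textbf{tile} is the quadruple of vectors around it.

\subsection{Layout of a board}

The intended contents of a $k$-board are as follows.

\begin{itemize}
\item \textbf{Square.} This consists of the cells with coordinates in $[1,Q_k]^2$. Inside it each active line carries a constant input symbol. The diagonal cells identify the symbols of the $i$th row and the $i$th column. These symbols spell, on separate tracks and followed by blanks:
\begin{itemize}
\item a fixed word $(\mathfrak p,k_0,k)$, where $\mathfrak p$ is a program;
\item a word of fixed length, the \textbf{record} of the board;
\item the records of the four neighbors;
\item $2c$ \textbf{orders}, each of which is a subset of $\{0,1\}^3$.
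\end{itemize}
The square holds the space-time diagram of a fixed deterministic universal machine, which runs $\mathfrak p$ on this input and must accept. We use the usual encoding, in which an accepted input has exactly one diagram. Between two squares, the $i$th active line carries the $i$th bits of the two records, so the copies of the records are correct.

\item \textbf{Taps.} For $i\le c$, the cell $(i,0)$ lies on the row of the corner. Its column brings it the $i$th order. The triple formed by the $i$th bit of its west vector, the $i$th bit of its east vector and the flag of the row must belong to this order. The other bits of the row are unchanged. The cells $(0,j)$ with $j\le c$ act likewise on the column of the corner, using the remaining orders.

\item \textbf{Slots.} These are the cells whose two coordinates exceed $Q_k$. Their tiles are specified in Section~\ref{sec.slots}.

\item \textbf{Crossings.} All other cells let data through in both directions.
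\end{itemize}
Unused data bits are zero.

Each cell other than a slot thus has a \textbf{role}, which tells which tiles it may carry. We call the cells $(0,j)$ \emph{row-signed} and the others \emph{column-signed}, and we include this in the role. The role is computable in polynomial time from $\mathfrak p,k_0,k$ and the coordinates.

The data part has bounded length, and there are $O(c)$ roles. We can therefore fix $c$ so large that the roles have distinct \textbf{codes} in the signal part, each with at least two nonzero bits.

A tile of a column-signed role adds its code, modulo $2$, to the signal of the column. It leaves the signal of the row unchanged, except for the one bit on which a tap may act. Row-signed roles are symmetric. A tile is \textbf{legal} if it has some role. The condition on the codes has the following consequence.
\begin{itemize}
\item[$(*)$] If a legal tile changes the signal of its column by the code of a column-signed role, then it has this role. The same holds for rows.
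\end{itemize}

For a cell of finite level $k>k_0$, some bits are \textbf{prescribed} on those of its edges which lie on lines of level $k$. For a slot, the whole tile is prescribed. For the other cells:
\begin{itemize}
\item the signal is prescribed to be the code of the role on the outgoing (north or east) edge of the signed line, and zero on the other edges;
\item the data is prescribed to be zero on idle lines.
\end{itemize}

\head{Local rules:} every cell of level greater than $k_0$ carries a legal tile. The cells of level $k_0$ and their coordinates are locally recognizable, and we impose the layout on them directly. On lines of level $k_0$, all signals and all idle data are zero.

\subsection{Rules verified by the program}

The record of a $k$-board consists, in this order, of a \textbf{state} $\sigma$, a word $\sigma^+$, a pair $(i,j)$ and two bits $\phi,\phi'$. The last three items are meant to be the state of the parent, the position, and the flags of the corner. The program verifies the following rules.

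\begin{itemize}
\item[(B1)] From left to right, the integers $i$ obey $(C_{k+1})$ with the bits $\phi$ as flags. If $i=0$ then $\phi=0$. If $i\neq0$, the orders require that $\phi$ is the flag of the column of the corner. The same holds vertically for $j$ and $\phi'$.
\item[(B2)] A board has the same $\sigma^+$ as its left neighbor if $i\ne0$, and as its lower neighbor if $j\ne0$. If $j=1$ and $1\le i\le|\sigma^+|$, the column of the corner carries the $i$th bit of the parent's record. The orders require this bit to be the $i$th bit of $\sigma^+$.
\item[(B3)] If $i=0$, the orders leave the column of the corner unchanged. If $i\ne0$, they require the bits prescribed on the north edge of the corner, and replace them by those prescribed on the south edge of the next corner above. They leave the other bits unchanged. The same holds for $j$ and the row.
\end{itemize}
The orders must be exactly those just described. They are thus a function of the five records.

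\head{Global behavior:}

\begin{lemma}\label{lem.boards}
In every configuration obeying the local rules, the following holds for all $k\ge k_0$.
\begin{enumerate}
\item[(a)] The rule $(C_k)$ has a solution on every path, which defines $M_{k+1}$.
\item[(b)] The cells of level $k$ follow the layout and carry their prescribed bits. The data of an active line of level $k$ is constant between consecutive cells of level $k$.
\item[(c)] Cells of level less than $k$ do not change the vector of a line of level greater than $k$.
\end{enumerate}
Moreover $(i,j)$ is always the true position of a board, and $\sigma^+$ is the state of its parent.
\end{lemma}

\begin{proof}
A path could a priori be a cycle, in which case we unroll it. Point (a) for all $k$ excludes this in the end.

For $k=k_0$ the statement is part of the local rules. Assume it for $k$. By (b), the $k$-boards have records obeying (B1)--(B3), and their taps execute the orders.

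By (B1), the integers $i$ and $j$ solve $(C_{k+1})$ for the true flags. The solution is unique, so it is the same in all rows of boards and in all planes. This gives (a) for $k+1$.

A line of level greater than $k+1$ has $(k+1)$-index $0$. By (B3), the taps of level $k$ leave it unchanged, and so do the crossings. This gives (c).

Consider a line of level $k+1$ between two consecutive corners of $k$-boards. By (c) for $k$, it is changed only by the taps of the first board. So (B3) enforces the prescribed bits at both corners and preserves the other bits. By $(*)$, the cells of level $k+1$ other than slots have their roles. This gives (b).

The claim about $\sigma^+$ follows from (B2).
\end{proof}

It follows that \emph{the vector on an edge of a line of finite level is determined by the letters and by the records of finitely many boards}. Indeed, the records determine the diagrams, the other data on active lines, and the prescribed bits. Between two consecutive cells of the level of the line, each bit passes from its outgoing value to its incoming value at the corresponding tap.

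Conversely, suppose that the letters come from regular points, and that records obeying the rules of the program are given. The same description then defines vectors on all edges, and these obey the local rules above.

\section{Information transports}\label{sec.transport}

\subsection{Tokens}

An \textbf{address} of level $k$ is a sequence $\alpha=(\alpha_k,\dots,\alpha_{k_0})$ with $0\le\alpha_l<2P_l$. Starting from $g\in M_{k+1}$, go to the site of $k$-index $\alpha_k$ in its $k$-gap. Then go to the site of $(k-1)$-index $\alpha_{k-1}$ in the $(k-1)$-gap of that site, and so on. The final site is denoted $\alpha(g)$, if it exists. Every site is $\alpha(g)$ for exactly one pair $(g,\alpha)$. An address has at most $2\,k!$ bits.

Describe each forbidden pattern of $W_G$ by a \textbf{walk} $(s_1,a_1),\dots,(s_n,a_n)$, where the $s_t$ are generators and the $a_t$ are letters. The walk occurs at $u$ if each site $us_1\cdots s_t$ has letter $a_t$.

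Run the enumeration of the forbidden walks for $k$ steps, and keep those of length $n\le\sqrt k$. For each of them, and each sequence $\gamma_0,\dots,\gamma_n$ of addresses of level $k$, write down the \textbf{test} formed by the instructions
\[(\gamma_{t-1},\gamma_t,s_t,a_t),\qquad t=1,\dots,n.\]
In total there are at most $k^{3/2}\,2^{2k!(\sqrt k+1)}$ instructions, which is less than $Q_{k+1}$ for large $k$. Concatenate the tests in lexicographic order, and pad with dummy instructions to get a list of length $Q_{k+1}$.

\head{Symbols:} the state of a $k$-board has a $G$-half and an $H$-half. The $G$-half consists of a \textbf{control} $(\alpha,\beta,s,a,\tin)$ and a bit $\tout$. Here $\alpha,\beta$ are addresses of level $k$, $s$ is a generator of $G$, $a$ is a $G$-letter and $\tin$ is a bit.

\head{Rules:} for a $k$-board at position $(i,j)$, the program verifies the following. A superscript $+$ refers to the parent.
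\begin{itemize}
\item[(S1)] If $j=0$, then $(\alpha,\beta,s,a)$ is that of the parent with the leading digits removed. We have $\tin=1$ if and only if $\tin^+=1$ and $i=\alpha^+_{k+1}$. If $i=\beta^+_{k+1}$, then $\tout^+=\tout$. If $i$ is the last index of its gap and $i<\beta^+_{k+1}$, then $\tout^+=0$.
\item[(S2)] If $1\le j\le Q_{k+1}$, then $(\alpha,\beta,s,a)$ is the $j$th instruction. If this instruction is a dummy or starts a test, then $\tin=1$. Otherwise $\tin$ is the bit $\tout$ of the lower neighbor. If the instruction ends a test, then $\tout=0$.
\item[(S3)] If $j>Q_{k+1}$, the control is the one given in Section~\ref{sec.slots}.
\end{itemize}

One more rule connects different planes. It concerns only $k_0$-boards, so we impose it as a local rule.
\begin{itemize}
\item[(S4)] A $k_0$-board with corner $(g,h)$ has $\tout=1$ if and only if the site $u=\beta(g)$ exists and has letter $a$, and some $k_0$-board with corner $(g',h)$, first address $\alpha'$ and bit $\tin=1$ satisfies $\alpha'(g')=us^{-1}$.
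\end{itemize}

The $H$-half obeys the symmetric rules, with rows and columns exchanged and with $W_H$ in place of $W_G$.

\head{Global behavior:} let $h\in H$ have level $k+1$ and index at most $Q_{k+1}$. The $k$-boards with corner $(g,h)$, for all $g\in M_{k+1}$ on all paths, have the same instruction $(\alpha,\beta,s,a)$. By (S1), the bit $\tin$ descends along $\alpha$ and the bit $\tout$ ascends along $\beta$. With (S4), this gives
\begin{equation}\label{eq.hop}
\tout(g,h)=1\iff
\begin{cases}
\beta(g)\text{ exists and has letter }a,\text{ and}\\
\beta(g)=\alpha(g')s\text{ for some }g'\in M_{k+1}\text{ with }\tin(g',h)=1.
\end{cases}
\end{equation}

\subsection{Slots}\label{sec.slots}

An \textbf{entry} consists of a tile, a $G$-control and an $H$-control of level $k$. A \textbf{block} is a $2\times2$ array of entries. It is coded by a fixed number of bits, which is $O(k!)$.

Consider a $k$-board at position $(i,j)$ with $i,j\ge P_{k+1}$. Write
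\begin{equation}\label{eq.slot}
i=P_{k+1}+4p+2\varepsilon+\xi,\qquad j=P_{k+1}+4q+2\varepsilon'+\eta,\qquad \varepsilon,\varepsilon',\xi,\eta\in\{0,1\}.
\end{equation}
Read the binary expansion of $p$ as a list of blocks. The entry of the board is the entry $(\xi,\eta)$ of the $q$th block. It gives the tile prescribed at the corner, which is a slot, and the controls required by (S3).

We use default values when $i$ or $j$ is less than $P_{k+1}$, when the entry is missing or ill-formed, and in place of a tile which is not legal for the flags of the corner. The default tile is that of a crossing, and the default controls are fixed arbitrarily.

\subsection{Choice of the constants}\label{sec.constants}

The record of a $k$-board has $O((k+1)!)$ bits. The rules (B1)--(B3) and (S1)--(S3) are checked by a single program $\mathfrak p$, in time polynomial in $(k+1)!$. It computes the $j$th instruction by arithmetic on $j$, without writing the list. To compute the roles of level $k+1$, it reads its own text from its input. It receives $k_0$ as an input and runs the enumerations of forbidden walks for only $k$ steps, so the polynomial does not depend on $k_0$.

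Since $Q_k$ grows faster than every polynomial in $(k+1)!$, we can fix $k_0$ so that for all $k\ge k_0$ the computation fits in the square and all the estimates above hold. This completes the definition of the SFT $X$.

\section{Proof of Theorem~\ref{thm.main}}

\subsection{Simulation}\label{sec.simulation}

\emph{The letters of every $x\in X$ belong to $W_G\times W_H$.} Suppose that a forbidden walk of $W_G$ occurs at $u_0$, and put $u_t=u_0s_1\cdots s_t$. For large $k$, this walk is tested at level $k$. Write $u_t=\gamma_t(g_t)$ with $g_t\in M_{k+1}$. The test with addresses $\gamma_0,\dots,\gamma_n$ is executed on some consecutive rows $h_1,\dots,h_n$ of level $k+1$. By \eqref{eq.hop} and induction, $\tout(g_t,h_t)=1$ for all $t$. For $t=n$ this contradicts (S2). The argument for $H$ is symmetric.

\medskip
\emph{The letters of a pair of regular points extend to exactly one point of $X$.} Fix $h\in H$ of level $k+1$, and consider the $G$-halves of all boards with corner in $G\times\{h\}$.

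The controls of the $k$-boards are given by (S2) or (S3). They use at most the bits $\tout$ of the previous row of the same test. Rule (S1) then gives the controls of the lower boards. Next, (S4) gives the bits $\tout$ of the $k_0$-boards, and (S1) gives the other bits $\tout$. Thus, by induction on the index of $h$:
\begin{itemize}
\item[$(**)$] In any point of $X$, the $G$-half of a board on a row of finite level is determined by finitely many letters. So is the $H$-half of a board on a column of finite level.
\end{itemize}
For regular points, this recursion defines all states, and hence all records. The only rule that could fail is $\tout=0$ at the end of a test. If it failed, following \eqref{eq.hop} backwards would produce an occurrence of a forbidden walk. So all rules hold. By the end of Section~\ref{sec.boards}, the records define a unique point of $X$.

\medskip
Hence $X$ is nonempty. Reading the symbols of $Y_G$ and $Y_H$ in the letters defines an equivariant continuous map $\pi:X\to Y_G\times Y_H$. It is onto because the product is minimal under $G\times H$. By Lemma~\ref{lem.free}, $X$ is strongly aperiodic.

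\subsection{Minimality}

Fix $x\in X$ and a finite set $F\subset G\times H$. We show that the pattern $x|_F$ occurs in every point of $X$. A site or line is called \textbf{singular} if it has infinite level in $x$.

\subsubsection{What determines a pattern}

\begin{lemma}\label{lem.determine}
There are $R$ and $k_1$, with $F\subset B_R\times B_R$, such that a point $x'\in X$ agrees with $x$ on $F$ whenever the following conditions hold.
\begin{enumerate}
\item[(i)] In both groups, $x'$ and $x$ have the same letters on $B_R$.
\item[(ii)] They have the same vectors on the edges of singular lines stored in $F$.
\item[(iii)] Each board of $x$ of level at most $k_1$, with corner in $B_R\times B_R$ and on a singular row, is a board of $x'$ with the same $G$-control. The same holds for singular columns and $H$-controls.
\end{enumerate}
\end{lemma}

\begin{proof}
The edges not covered by (ii) lie on lines of finite level. They are determined by finitely many letters and records, hence by finitely many letters and by the states of finitely many boards. Let $k_1$ bound the levels of these boards.

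Consider the $G$-half of one of them. If its row is not singular, it is determined by finitely many letters, by $(**)$. If its row is singular, then (S1) and (S4) determine it from finitely many letters and from the controls of finitely many boards of level at most $k_1$ with the same $H$-coordinate. The $H$-halves are symmetric. Take $R$ large enough to contain everything that was used.
\end{proof}

\subsubsection{Recovering the singular data at a finite level}

Let $z\in Z_G$ and $z'\in Z_H$ be points from which the letters of $x$ are obtained. For each path of $G$ meeting $B_R$, let $I$ be the smallest interval of this path containing its sites in $B_R$. Define intervals $J_1,\dots,J_N$ in $H$ in the same way.

Take $k>k_1$ so large that:
\begin{itemize}
\item all these intervals lie in $B_k$;
\item their non-singular sites have level less than $k$;
\item every list of $N$ blocks of level $k$ is coded by an integer less than $P_{k+1}/8$, and $N<P_{k+1}/8$.
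\end{itemize}
The last condition can be met because a block has $O(k!)$ bits, whereas $\log_2P_{k+1}=(k+1)!$.

To each interval $I$ we attach two consecutive sites $g^0,g^1$ of $M_{k+1}$ on its path. If $I$ contains a singular site, this site is $g^1$. Otherwise $I$ lies strictly between $g^0$ and $g^1$. In both cases $I$ is covered by the $k$-gaps of $g^0$ and $g^1$. We attach sites $h^0,h^1$ to each $J_q$ in the same way.

For each pair $(I,J_q)$ we choose a block, whose entry $(\xi,\eta)$ is intended for the corner $(g^\xi,h^\eta)$. Its controls are those of the four $k$-boards with these corners in $x$. Its tiles are as follows.
\begin{itemize}
\item If $I$ and $J_q$ both contain a singular site, the tile at $(g^1,h^1)$ is that of $x$.
\item If only $J_q$ does, then by Lemma~\ref{lem.boards}(c) the row $h^1$ carries in $x$ a constant vector $v$ along $I$. At $(g^0,h^1)$ and $(g^1,h^1)$ we put a column-signed crossing whose west and east vectors are $v$.
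\item If only $I$ does, we proceed symmetrically.
\end{itemize}
All other tiles are the default one.

Let $p(I)$ code the list of the $N$ blocks chosen for $I$. Apply Lemma~\ref{lem.indices} at level $k+1$ to $z$ and to the sites $g^1$, which lie on distinct paths. We request for $g^1$ the index
\[P_{k+1}+4p(I)+2\varepsilon+1,\]
where $\varepsilon$ is its mark in $x$, together with the flag that it has in $x$. Apply the lemma also to $z'$, requesting for the site $h^1$ of $J_q$ the index $P_{k+1}+4q+2\varepsilon'+1$, again with its mark and flag in $x$. We obtain nonempty open sets $O\subset Z_G$ and $O'\subset Z_H$.

Let $x'\in X$ have letters obtained from a point of $O\times O'$. We verify the conditions of Lemma~\ref{lem.determine}.

\emph{Condition (i).} The non-singular sites of $B_R$ have level less than $k$, so they keep their letters. The singular sites now have level $k+1$, and they have the same flags and marks as before.

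By \eqref{eq.slot}, the $k$-board of $x'$ with corner $(g^\xi,h^\eta)$ receives the intended entry. The tile copied from $x$ is legal, since the flags of its two lines have not changed.

\emph{Condition (ii).} Consider the singular row $h^1$ of some $J_q$, along an interval $I$. In $x'$ this row has level $k+1$, so cells of level less than $k$ do not change it.

If $g^1\in I$, the row therefore carries along $I$ the west vector of the tile at $(g^1,h^1)$ before $g^1$, and its east vector after $g^1$. The same is true in $x$.

Otherwise, the row leaves $(g^0,h^1)$ with the vector $v$ and reaches $(g^1,h^1)$ with the vector $v$. Each bit meets only one tap of level $k$ in between, so the row carries $v$ all along. Columns are symmetric.

\emph{Condition (iii).} Consider a board as in (iii), on a singular row $h^1$. It descends from a $k$-board with corner $(g^\xi,h^1)$ through boards on the same row. These boards have the same corners and positions in $x$ and $x'$, because the hierarchy below $M_{k+1}$ is preserved on $B_{\rho_{k+1}}$. The $k$-board has the same $G$-control in both points, and (S1) transmits this equality downwards. Columns are symmetric.

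\medskip
Hence $x'|_F=x|_F$. The letters of an arbitrary point of $X$ are obtained from a point of the minimal system $Z_G\times Z_H$, whose orbit meets $O\times O'$. So every point of $X$ contains $x|_F$, and $X$ is minimal. This proves point 1.

\subsection{Fibres}

If $Y_G$ and $Y_H$ are free, the maps $Z_K\to Y_K$ are almost one-to-one. By Baire's theorem, each $Z_K$ has a regular point which is alone in its fibre. By Section~\ref{sec.simulation}, the image in $Y_G\times Y_H$ of this pair of points has a single preimage under $\pi$. This proves point 2.

In the situation of point 3 we have $Z_K=Y_K$, so $\pi$ is one-to-one above all regular pairs. The permutation $T$ induces a homeomorphism of $Z_K$ which is piecewise a shift. It thus preserves every invariant probability measure. Consecutive sites of $M_{k+1}$ on a path are at least $P_k$ apart, so a given site belongs to $M_{k+1}$ with probability at most $1/P_k$. Regular points therefore have full measure. Applying this to the two marginals of an invariant measure on $Y_G\times Y_H$ proves point 3. \qed

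\section{Proofs of the other statements}

\begin{proof}[Proof of Theorem~\ref{thm.cantor}]
By Lemma~\ref{lem.paths} we may assume that the $G$-system $Z$ is free. Let $U_1,U_2,\dots$ be a computable list of its clopen sets, and put $U_p=\emptyset$ for $p\le0$. Let $Z'$ and $W$ be the systems of Section~\ref{sec.structure} for the one-point $H_1$-subshift. For $h\in H_1$ of finite level $k$ and index $i$, put $p(h)=\lfloor(i-P_k)/4\rfloor$.

Let $D$ be the set of pairs $(w,b)\in W\times\{0,1\}^{G\times H_1}$ for which some $z\in Z$ satisfies
\[b(g,h)=1\iff z\cdot g\in U_{p(h)}\]
for all $g\in G$ and all $h$ of finite level. This is an effective $(G\times H_1)$-subshift. By Lemma~\ref{lem.indices} and the minimality of $Z'$, every $p\ge1$ occurs as some $p(h)$ in every $w$. So $z$ is unique, and $(w,b)\mapsto z$ is a computable factor map.

Consider a pattern of $(w,b)$ on $B_r\times B_r$. Let $h\in B_r$ have infinite level. Since $Z$ is free, there is $p$ such that $b(g,h)=1\iff z\cdot g\in U_p$ for all $g\in B_r$. These sites $h$ lie on distinct paths. Lemma~\ref{lem.indices} therefore gives them a large finite level and these values of $p$, while preserving all letters on $B_r$ and the values $p(h)$ at the other sites. The pattern is thus forced on a nonempty open subset of the minimal system $Z\times Z'$. Hence $D$ is minimal.

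It remains to apply Theorem~\ref{thm.main} to $D$ and the one-point $H_2$-subshift.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.groups}]
A finitely generated, recursively presented group with a strongly aperiodic SFT has decidable word problem~\cite{Je1}.

Conversely, let $\Lambda=G\times H$ have finite index in $\Gamma$. Both factors are finitely generated and have decidable word problem, so $\Lambda$ has a minimal free SFT $X$. Consider the colorings $\omega:\Gamma\to\Lambda\backslash\Gamma$ such that $\omega(us)=\omega(u)s$ for all generators $s$. The sites of color $\Lambda$ form a left coset of $\Lambda$, on which we write a point of $X$. This defines a $\Gamma$-SFT. It consists of finitely many copies of $X$, permuted transitively, and the stabilizer of each copy is a conjugate of $\Lambda$ acting as on $X$. So it is minimal and free.

In a branch group, the rigid stabilizer of the first level has finite index and is a direct product of at least two infinite groups.
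\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.plane}]
Infinite minimal $\Z$-subshifts are free, so points 2 and 3 of Theorem~\ref{thm.main} apply. If $\mu$ is an invariant measure on the product, then $\mu(\,\cdot\times B)$ is shift-invariant for every Borel set $B$. When both factors are uniquely ergodic, this forces $\mu$ to be the product measure. By point 3 it has a unique lift to $X$, for which $\pi$ is an isomorphism.
\end{proof}

\appendix

\section{Free minimal effective extensions}\label{app.free}

We show that every minimal effective $K$-system $Y$ has a free minimal effective extension. When $Y$ is already free, this step is skipped.

We construct systems $Z_n$ of pairs $(y,\kappa)$, where $y\in Y$ and $\kappa$ consists of $n$ new tracks, starting from $Z_0=Y$. Each $Z_n$ is defined over $Y$ by finitely many local rules, which involve only $\kappa$ and the first $n$ tracks $y^{(n)}$ of $y$. It has a computable point, and there is a computable $d_n$ with the following gluing property.
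\begin{itemize}
\item[$(G_n)$] Let $(y,\kappa),(y',\kappa')\in Z_n$ and $A\subset K$, with $y^{(n)}=y'^{(n)}$ on $AB_{d_n}$. Then there is $(y,\kappa'')\in Z_n$ with $\kappa''=\kappa'$ on $A$ and $\kappa''=\kappa$ outside $AB_{d_n}$.
\end{itemize}
By $(G_n)$ and the minimality of $Y$, the patterns of $Z_n$ are those which occur when the new tracks of the computable point are modified on a finite set in accordance with the rules. So the language of $Z_n$ is recursively enumerable, and hence decidable.

\head{Construction of $Z_{n+1}$.} By $(G_n)$ and minimality, there is $\rho$ with the following property. Every $y$ has a lift in $Z_n$ which contains, inside $B_\rho$, all the patterns of $(y^{(n)},\kappa)$ on $B_n$ occurring in $Z_n$. For each pattern $q$ of $y^{(n)}$ on $B_{\rho+d_n}$, take such a lift extending $q$, and let $\varphi(q)$ be its pattern $\kappa|_{B_\rho}$. Both $\rho$ and $\varphi$ can be found by search.

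To \emph{repair} a point at $g$ is to write on $gB_\rho$ the pattern $\varphi(q)$, where $q$ is the pattern of $y^{(n)}$ around $g$. By $(G_n)$, this can be done by changing $\kappa$ only on $gB_{\rho+d_n}$.

Fix $r>\max(n,2\rho+2d_n)$. Let $Z_{n+1}$ consist of the triples $(y,\kappa,e)$, with $(y,\kappa)\in Z_n$ and $e:K\to\{0,\dots,|B_r|\}$, such that:
\begin{itemize}
\item distinct sites at distance at most $r$ have distinct values of $e$;
\item every site is within distance $r$ of a zero of $e$;
\item the point is repaired at every zero of $e$.
\end{itemize}
Repairs at distinct zeros do not interfere. Choosing $e$ greedily and repairing thus gives a computable point.

\head{Proof of $(G_{n+1})$.} Take $d_{n+1}=9r$, and write $A^t=AB_{tr}$. Keep the zeros of $e'$ in $A^3$ and the zeros of $e$ outside $A^7$. Complete them to a maximal set of sites at mutual distances greater than $r$. The new zeros lie in $A^8\setminus A^2$.

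Use $e'$ on $A$ and $e$ outside $A^9$, and give nonzero values greedily to the remaining sites which are not zeros. By $(G_n)$, glue $\kappa'$ on $A^4$ to $\kappa$ outside $A^5$. The zeros that were kept are still repaired. Finally, repair at the new zeros, which changes nothing outside $A^9\setminus A$.

\head{Conclusion.} The sequences whose truncations lie in all the $Z_n$ form an effective system, which is nonempty by compactness. It is minimal, because each of its patterns occurs around every zero of a later track. It is free, because a period $\gamma\ne1$ would give $e(\gamma)=e(1)$ on a track with $r\ge|\gamma|$.

\section{Construction of the paths}

Let $Z$ be free, minimal and effective. If $K$ has an element $a$ of infinite order, we take $T(g)=ga$. Otherwise $K$ is one-ended, since by Stallings' theorem~\cite{St} a finitely generated group with more than one end has an element of infinite order. In this case we first build an almost one-to-one extension of $Z$ carrying a forest.

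\subsection{A spanning forest with infinite components}

We construct increasing sequences of disjoint local sets $F_n$ (present) and $N_n$ (absent) of edges of the Cayley graph, starting from empty sets. They satisfy:
\begin{itemize}
\item $F_n$ is a forest whose components have bounded size, at least $2^n$;
\item the endpoints of each edge of $N_n$ are joined by a path of bounded length avoiding $N_n$.
\end{itemize}
The Cayley graph without $N_n$ is then connected and bi-Lipschitz equivalent to the original one, so it is one-ended.

Let $E_n$ be the set of edges in $B_n$. Call $C\subset E_n$ \emph{admissible} at $z$ if:
\begin{itemize}
\item $F_n\cap E_n\subset C$ and $C\cap N_n=\emptyset$;
\item $F_n\cup C$ is a forest;
\item the graph stays connected when $N_n$ and $E_n\setminus C$ are removed.
\end{itemize}
Connectedness is witnessed by finitely many detours. By one-endedness, its failure is witnessed by a finite component. By compactness, admissibility is therefore constant on the atoms of a computable clopen partition, with witnesses of bounded size. We take the atoms of diameter at most $2^{-n}$.

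\head{First step.} By (L1), choose a nonempty clopen subset $V$ of each atom, for each $C$ admissible on that atom. We make the visits to all these sets far apart, compared with $n$, with the witnesses and with the components of $F_n$. At each visit to $V$, declare the translate of $C$ present and that of $E_n\setminus C$ absent. No component or witness meets two visits. So the present edges still form a forest with bounded components, and the absent edges still have bounded detours.

\head{Second step.} By (L2), label the edges locally by integers, with distinct labels on the edges touching a same component. As in Bor\r{u}vka's algorithm, each component adds the outgoing non-absent edge with the least label. When one follows these choices, labels strictly decrease until an edge is chosen from both sides. So no cycle is created, components stay bounded, and the least size at least doubles. This defines $F_{n+1}$ and $N_{n+1}$.

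\medskip
Let $\hat Z$ be the set of pairs $(z,\Phi)$, where $\Phi$ is a forest containing every $F_n$ and avoiding every $N_n$. It is effective and projects onto $Z$, and all components of $\Phi$ are infinite.

For such a pair, $C=\Phi\cap E_n$ is admissible. Indeed, a finite component left by the removal would contain a component of $\Phi$. So $C$ is forced above an open subset of the atom of $z$. Hence every nonempty open subset of $\hat Z$ contains the full preimage of a nonempty open subset of $Z$, and $\hat Z$ is minimal.

For each $n$, the points of $Z$ for which all edges of $E_n$ are eventually decided form a dense open set. By Baire's theorem, $\hat Z\to Z$ is almost one-to-one.

\subsection{From the forest to the permutation}

Take a local proper edge coloring of the Cayley graph with colors in $\Z/m\Z$. Let $\theta_i$ exchange the endpoints of each edge of $\Phi$ of color $i$, and put $T=\theta_m\circ\cdots\circ\theta_1$. This is a local permutation on $\hat Z$.

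Suppose that $T$ has a finite orbit. Then the map $(u,i)\mapsto(\theta_i(u),i+1)$ has a finite orbit $\Omega$, which traces a closed walk in a tree. Let $(u,i)\in\Omega$. If $u$ has no edge of color $i$ in $\Phi$, then $(u,i+1)\in\Omega$. If $uv$ is such an edge, the walk crosses it and must cross it back. So $(v,i)\in\Omega$, and again $(u,i+1)\in\Omega$.

Thus $\Omega$ contains $(u,j)$ for all $j$, and the walk visits every neighbor of $u$ in $\Phi$. It therefore visits a whole component of $\Phi$, which is infinite. This contradiction completes the proof of Lemma~\ref{lem.paths}. \qed

\begin{thebibliography}{99}
\bibitem{ABH} N.~Aubrun, N.~Bitar, S.~Huriot-Tattegrain. Strongly aperiodic SFTs on generalized Baumslag--Solitar groups. \emph{Ergodic Theory Dynam. Systems} 44 (2024).
\bibitem{AS} N.~Aubrun, M.~Sablik. Simulation of effective subshifts by two-dimensional subshifts of finite type. \emph{Acta Appl. Math.} 126 (2013).
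\bibitem{Ba} S.~Barbieri. A geometric simulation theorem on direct products of finitely generated groups. \emph{Discrete Analysis} (2019).
\bibitem{BS} S.~Barbieri, M.~Sablik. A generalization of the simulation theorem for semidirect products. \emph{Ergodic Theory Dynam. Systems} 39 (2019).
\bibitem{BSS} S.~Barbieri, M.~Sablik, V.~Salo. Soficity of free extensions of effective subshifts. arXiv:2309.02620.
\bibitem{Bi} N.~Bitar. Realizability of subgroups by subshifts of finite type. arXiv:2406.04132.
\bibitem{CGPV} A.~Callard, P.~Guillon, L.~Paviet Salomon, P.~Vanier. Pimp my fixpoint: sofic realization of multidimensional substitution-based shift spaces. arXiv:2609.28207.
\bibitem{DR} B.~Durand, A.~Romashchenko. The expressiveness of quasiperiodic and minimal shifts of finite type. \emph{Ergodic Theory Dynam. Systems} 41 (2021). arXiv:1802.01461.
\bibitem{DRS} B.~Durand, A.~Romashchenko, A.~Shen. Fixed-point tile sets and their applications. \emph{J. Comput. System Sci.} 78 (2012).
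\bibitem{FT} J.~Frisch, O.~Tamuz. Symbolic dynamics on amenable groups: the entropy of generic shifts. \emph{Ergodic Theory Dynam. Systems} 37 (2017).
\bibitem{GS} S.~Gangloff, M.~Sablik. Simulation of minimal effective dynamical systems on the Cantor sets by minimal tridimensional subshifts of finite type. arXiv:1806.07799.
\bibitem{GJS} S.~Gao, S.~Jackson, B.~Seward. A coloring property for countable groups. \emph{Math. Proc. Cambridge Philos. Soc.} 147 (2009).
\bibitem{Ho} M.~Hochman. On the dynamics and recursive properties of multidimensional symbolic systems. \emph{Invent. Math.} 176 (2009).
\bibitem{Je1} E.~Jeandel. Aperiodic subshifts of finite type on groups. arXiv:1501.06831.
\bibitem{Je2} E.~Jeandel. Translation-like actions and aperiodic subshifts on groups. arXiv:1508.06419.
\bibitem{St} J.~Stallings. \emph{Group theory and three-dimensional manifolds}. Yale University Press, 1971.
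\end{thebibliography}

\end{document}
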